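\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathscr C}
\newcommand{\ud}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ind}{\mathbf 1}
\newcommand{\by}{\mathbf y}
\newcommand{\st}{\mathsf s}
\newcommand{\mv}{\mathsf m}
\newcommand{\dir}{\mathsf d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Uniqueness in law for non-affine SVEs of Heston type]{Uniqueness in law for non-affine Stochastic Volterra Equations of Heston type with general kernels}
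\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic Volterra equations; Uniqueness in law; Degenerate noise; Rough volatility}
\subjclass[2020]{60H20, 45D05, 60G55}

\begin{document}

\begin{abstract}
We prove uniqueness in law for Stochastic Volterra Equations (SVEs) on $\R_+^m\times\R^{d-m}$ whose covariance degenerates on the boundary like that of an affine process, but whose parameters are analytic, or Gevrey, functions of the whole state. The drift is strictly inward on the boundary, and no smallness or growth condition is imposed. The kernels may be singular and need not be of convolution type. For every Hurst index, this covers rough Heston models in which the mean reversion, the volatility of variance and the leverage depend on the variance, the price and past returns. It also shows that the nearly unstable quadratic Hawkes processes of Dandapani, Jusselin and Rosenbaum converge in the rough regime, where tightness was known. The proof uses a signed branching expansion around affine equations, which we bound by interpolating between two positive expansions.
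\end{abstract}

\maketitle

\section{Introduction}

This paper studies uniqueness in law for the Stochastic Volterra Equation (SVE)
\begin{equation}\label{SVE}
X_t=X_0+\int_0^t\Gamma(t,s)\,\ud Z_s,\qquad Z_t=\int_0^t b(X_s)\,\ud s+\int_0^t\sigma(X_s)\,\ud B_s,
\end{equation}
in the convex domain $\C=\R_+^m\times\R^{d-m}$. The process $Z$ takes values in $\R^n$, the matrix kernel $\Gamma$ may blow up on the diagonal, and the covariance has the form
\begin{equation}\label{cov}
a(x):=\sigma(x)\sigma(x)^\top=A^0(x)+\sum_{i=1}^m x_iA^i(x).
\end{equation}
The first $m$ coordinates play the role of variances. When one of them vanishes, so does the noise that it drives in the other coordinates. This is what we mean by Heston type.

Existence is well understood. \cite{AAS25} construct weak solutions in closed convex sets for continuous coefficients and general scalar kernels that preserve nonnegativity, a notion due to \cite{Alf23}. They obtain uniqueness for Lipschitz coefficients and for affine square-root equations. The known routes to uniqueness do not reach \eqref{SVE}--\eqref{cov}, for two reasons.

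First, pathwise uniqueness is not available. For the kernel $t^{H-1/2}$ and a scalar equation, \cite{MS15} prove it when the H\"older exponent of $\sigma$ exceeds $1/(1+2H)$. It fails for the square root, as shown by \cite{Hub26}, \cite{Neu26} and \cite{XZ26}.

Second, the results on uniqueness in law need an algebraic identity, an elliptic noise or a scalar equation. Affine equations are treated through their Fourier--Laplace transform by \cite{ALP19}, and polynomial equations through their moments by \cite{ACPPS24}. \cite{Ham23} treats general coefficients when $\sigma$ is nondegenerate. For the related stochastic heat equation, see \cite{Han26} for nondegenerate noise and \cite{LXY26} for a scalar branching noise. The boundary cannot be removed by localization, since the rough square-root process has an atom at zero \citep{FGW26}. For the same reason, a change of its drift at zero is out of reach of Girsanov's theorem.

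Our main result, Theorem~\ref{thm:main}, says that an affine Volterra model remains unique in law when its parameters become smooth functions of the state, in the Gevrey sense. It applies in particular to:
\begin{itemize}
\item rough Heston models with nonlinear drift, and with volatility of variance and correlation depending on the variance and on the price path (Example~\ref{ex:heston});
\item the super-Heston rough volatility model with Zumbach effect of \cite{DJR21}, whose microscopic approximations therefore converge (Corollary~\ref{cor:hawkes}).
\end{itemize}
To our knowledge, this is the first uniqueness theorem for singular kernels and general nonlinear coefficients with a degeneracy of this type. For diffusions, related results with less regular coefficients are due to \cite{ABBP02}, \cite{BP08} and \cite{FP15}. They rest on estimates for finite-dimensional degenerate operators, which we do not have here.

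As in \cite{SV79}, we perturb around frozen coefficients, and as in \cite{AT00}, we use a branching dual that carries signs. Two further steps make this work. We bound each term of the expansion by a geometric mean of two positive terms. The first kind can be summed by a submartingale inequality, and the second is estimated crudely and enters with a small exponent. This only shows that nearly affine equations are \emph{almost} unique. However, the error is so small that it can be summed over all tubes in which the path may lie, and a positivity argument then gives exact uniqueness.

Section~\ref{S:main} states the results and Section~\ref{S:ex} gives examples. Section~\ref{S:kernel} proves comparison inequalities for kernels that preserve nonnegativity. Sections~\ref{S:prop} and~\ref{S:thm} contain the main proofs, and the appendix deals with the continuation of solutions.

\textbf{Notation.} We set $\Delta=\{(t,s):0\le s\le t\}$ and extend kernels by zero for $s>t$. We write $(e_i)$ for the canonical basis of $\R^n$, $\dir_r$ for the Dirac mass at $r$, $\|\cdot\|_2$ for the $L^2$ norm in time, and $\|\mu\|$ for the total variation of a measure. Products of complex vectors are bilinear.

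\section{Main uniqueness results}\label{S:main}

Let $1\le m\le\min(d,n)$. A \emph{solution} is a continuous adapted pair $(X,Z)$ satisfying \eqref{SVE} on some filtered probability space. Equivalently, the first identity in \eqref{SVE} holds, and $Z$ is a continuous semimartingale started at $0$ with drift $b(X)$ and covariance $a(X)$.

\begin{assumption}\label{A:reg}
The kernel $\Gamma:\Delta\to\R^{d\times n}$ is measurable. For every $T$ there are $C_\Gamma>0$ and $\gamma\in(0,1/2]$ such that
\begin{equation}\label{holder}
\int_0^T|\Gamma(t,r)-\Gamma(s,r)|^2\,\ud r\le C_\Gamma(t-s)^{2\gamma},\qquad 0\le s\le t\le T.
\end{equation}
\end{assumption}

Following \cite{AAS25}, a kernel $G:\Delta\to\R_+$ \emph{preserves nonnegativity} if, for all $t_1<\dots<t_K$ and all reals $c_1,\dots,c_K$,
\[
\sum_{l\le j}c_lG(t_j,t_l)\ge0\ \text{ for all }j\quad\Longrightarrow\quad\sum_{l:\,t_l\le t}c_lG(t,t_l)\ge0\ \text{ for all }t.
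\]
Let $\mathcal K$ be the set of such kernels that are continuous, positive on the diagonal and nonincreasing in the first variable.

\begin{assumption}\label{A:pos}
For $1\le i\le m$, the $i$th row of $\Gamma$ is $\Gamma_ie_i^\top$ with $\Gamma_i\ge0$, and:
\begin{enumerate}
\item[(i)] there are $\Gamma_{i,M}\in\mathcal K$ that satisfy \eqref{holder} uniformly in $M$, with $\Gamma_{i,M}(t,\cdot)\to\Gamma_i(t,\cdot)$ in $L^2$ for every $t$;
\item[(ii)] for every $T$, the function $s\mapsto\int_s^{T+1}\Gamma_i(t,s)\,\ud t$ is bounded above and away from zero on $[0,T]$.
\end{enumerate}
\end{assumption}

Condition (i) is the one under which \cite{AAS25} prove existence, and (ii) holds for any nonzero convolution kernel satisfying (i). The other rows of $\Gamma$ are subject only to Assumption~\ref{A:reg}.

A smooth function $f$ on an open set is \emph{Gevrey} if on each compact subset $|\partial^\alpha f|\le C^{|\alpha|+1}(\alpha!)^\varsigma$ for all $\alpha$, with some $C$ and $\varsigma>1$. The class contains all real analytic functions, as well as cutoff functions and partitions of unity.

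\begin{assumption}\label{A:coef}
There are subspaces $E_0,\dots,E_m$ spanning $\R^n$, with $e_j\perp E_i$ whenever $1\le j\le m$ and $j\ne i$, such that \eqref{cov} holds on $\C$ and:
\begin{enumerate}
\item[(i)] $b,A^0,\dots,A^m$ are Gevrey on a neighbourhood of $\C$, on which $A^i(x)$ is symmetric and positive semidefinite with range $E_i$;
\item[(ii)] $b_i(x)>0$ whenever $x\in\C$, $1\le i\le m$ and $x_i=0$.
\end{enumerate}
\end{assumption}

The orthogonality condition is the usual admissibility condition for affine covariances \citep{DFS03}. Let $\Pi_i$ be the orthogonal projection on $E_i$. Since the $E_i$ span $\R^n$, we have $\Pi_ie_i\ne0$ for $1\le i\le m$.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{A:reg}, \ref{A:pos} and~\ref{A:coef} hold, and let $X_0\in\C$. On any time interval $[0,T]$, all solutions $(X,Z)$ of \eqref{SVE} with $X$ valued in $\C$ have the same law. If $b$ and $\sigma$ have linear growth on $\C$, such a solution exists.
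\end{theorem}

The proof is in Section~\ref{S:thm}.

\begin{remark}
The theorem does not cover curved boundaries, correlations between two of the constrained coordinates, or coefficients of finite smoothness. When $m=1$ the second restriction is void. For instance, on a half-space one may take $a(x)=x_1A(x)$ with any positive definite Gevrey $A$.
\end{remark}

\subsection{Almost uniqueness for nearly affine coefficients}\label{S:near}
Fix $T>0$, $c_0\in(0,1)$ and $\varsigma>1$. Let $\bar b(t)$ and the symmetric matrices $\bar A^i(t)$, $0\le i\le m$, be piecewise constant in $t$, with
\[
|\bar b|\le c_0^{-1},\qquad \min_{1\le i\le m}\bar b_i\ge c_0,\qquad c_0\Pi_i\le\bar A^i\le c_0^{-1}\Pi_i .
\]
For $\delta\in(0,1)$, consider real coefficients of the form
\begin{equation}\label{pert}
\begin{aligned}
b(t,x)&=\bar b(t)+\delta\int e^{\ii\eta\cdot x}\,\mathfrak b(t,\eta)\,\pi(\ud\eta),\\
A^i(t,x)&=\bar A^i(t)+\delta\int e^{\ii\eta\cdot x}\,\mathfrak a^i(t,\eta)\,\pi(\ud\eta).
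\end{aligned}
\end{equation}
Here $\mathfrak b$ and the symmetric matrices $\mathfrak a^i=\Pi_i\mathfrak a^i\Pi_i$ are complex, piecewise constant in $t$ and bounded by $c_0^{-1}$. The probability measure $\pi$ on $\R^d$ satisfies
\begin{equation}\label{tails}
\|\eta\|_{L^p(\pi)}\le \frac{p^\varsigma}{c_0\delta},\qquad p\ge1.
\end{equation}
The covariance is $a(t,x)=A^0(t,x)+\sum_{i=1}^m x_i^+A^i(t,x)$.

\begin{prop}\label{prop:main}
Let Assumptions~\ref{A:reg} and~\ref{A:pos} hold, and let $X_0\in\C$. There is $K_0$, and for each $\vartheta\in(0,1/2)$ there are $C_\vartheta$ and $\delta_\vartheta>0$, with the following property. If $\delta\le\delta_\vartheta$, any two solutions for the coefficients \eqref{pert} satisfy
\[
\Bigl|\E\, e^{\ii\int_0^T\psi\cdot\ud Z}-\E'e^{\ii\int_0^T\psi\cdot\ud Z'}\Bigr|\le\bigl(C_\vartheta\delta^{1/2}\bigr)^k\bigl(k/\delta+\|\psi\|_2\bigr)^{K_0\vartheta k}
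\]
for all $k\ge1$ and $\psi\in L^2([0,T];\R^n)$. The constants depend only on $c_0,\varsigma,T,\Gamma,X_0,(E_i)$ and, where indicated, on $\vartheta$.
\end{prop}

The proof is in Section~\ref{S:prop}. The bound does not tend to zero as $k\to\infty$. It is nevertheless smaller than $e^{-k}$ when $k$ and $\|\psi\|_2$ are of the order of any given power of $1/\delta$, provided $\vartheta$ and then $\delta$ are small.

\section{Examples of kernels and coefficients}\label{S:ex}

\subsection{Kernels}
Let $G\ne0$ be completely monotone. The convolution kernel $G(t-s)$ satisfies Assumption~\ref{A:pos} as soon as it satisfies \eqref{holder}, by \citet[Proposition 3.5]{AAS25}. This covers $G(t)=t^{H-1/2}$ for all $H\in(0,1/2]$. The same result gives condition (i) for the time-changed kernels $G(\int_s^th)$ of \citet[Example 2.4]{AAS25}. In that example $h\ge\lambda>0$ on $[0,T+1]$. The integral in (ii) therefore lies between $G(\int_0^{T+1}h)$ and $\int_0^{T+1}G(\lambda t)\,\ud t$.

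\subsection{Rough volatility with feedback}

\begin{example}\label{ex:heston}
Let $X=(V,P,Y)$ consist of a variance, a log-price and a moving average of returns:
\begin{align*}
V_t&=V_0+\int_0^t(t-s)^{H-1/2}\bigl(\theta(X_s)\,\ud s+\xi(X_s)\sqrt{V_s}\,\ud B^1_s\bigr),\\
\ud P_t&=-\tfrac12L(X_t)^2V_t\,\ud t+L(X_t)\sqrt{V_t}\,\bigl(\varrho(X_t)\,\ud B^1_t+\sqrt{1-\varrho(X_t)^2}\,\ud B^2_t\bigr),\\
Y_t&=\int_0^tk(t-s)\,\ud P_s .
\end{align*}
Suppose that $k$ satisfies \eqref{holder} and that $\theta,\xi,L,\varrho$ are Gevrey near $\C$, with $\xi>0$, $L>0$, $|\varrho|<1$, and $\theta>0$ on $\{V=0\}$. Theorem~\ref{thm:main} applies for every $H\in(0,1/2]$, with $m=1$, $n=2$, $E_0=\{0\}$ and $E_1=\R^2$.
\end{example}

\citet[Assumption 5 and Theorem 6]{DJR21} study nearly unstable quadratic Hawkes processes with tail index $\alpha$. They prove that the triple formed by the rescaled counting process, its compensated version and the price is $C$-tight on $[0,1]$. For $\alpha\in(1/2,1)$, every limit point is of the form $(\int V\,\ud t,\int\sqrt V\,\ud B^1,\int\sqrt V\,\ud B^2)$, where $B^1,B^2$ are independent Brownian motions and
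\begin{equation}\label{djr}
V_t=\frac12\int_0^tf^{\alpha,\lambda}(t-s)\Bigl((1+Y_s^2)\,\ud s+\sqrt{\frac{V_s}{\lambda\mu^*}}\,\ud B^1_s\Bigr),\quad Y_t=\int_0^tk(t-s)\sqrt{V_s}\,\ud B^2_s .
\end{equation}
Here $\lambda,\mu^*>0$, the function $k$ is $C^1$, and $f^{\alpha,\lambda}$ is the Mittag-Leffler density.

\begin{corollary}\label{cor:hawkes}
For $\alpha\in(1/2,1)$, the system \eqref{djr} is unique in law, and the rescaled quadratic Hawkes processes converge in law.
\end{corollary}

\begin{proof}
The kernel $f^{\alpha,\lambda}$ is completely monotone and satisfies \eqref{holder} with $\gamma=\alpha-1/2$. Apply Theorem~\ref{thm:main} with $b(v,y)=(1+y^2,0)$, $A^0=0$ and $A^1=\operatorname{diag}(1/(\lambda\mu^*),1)$. Each limit point is the same functional of $(V,Y,Z)$, so there is only one.
\end{proof}

\section{Comparison results for kernels that preserve nonnegativity}\label{S:kernel}

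In this section $\Gamma$ denotes one of the scalar kernels $\Gamma_i$, and $T$ is arbitrary. For $u\in L^2$ and a finite complex measure $\mu$, set
\[
\Gamma u(s)=\int_0^s\Gamma(s,r)u(r)\,\ud r,\qquad\Gamma^*\mu(r)=\int_{(r,T]}\Gamma(s,r)\,\mu(\ud s).
\]
By \eqref{holder}, $\Gamma u$ is continuous, $\|\Gamma u\|_\infty\le C\|u\|_2$ and $\|\Gamma^*\mu\|_2\le C\|\mu\|$. On an interval $I$, the constant becomes $C|I|^\gamma$. Hence, for a complex $U\in L^2$, a continuous $f$ and a finite measure $\nu$, contraction on short intervals gives unique solutions $y=y[U,f]\in C([0,T])$ and $\chi=\chi[U,\nu]\in L^2$ of
\[
y=f+\Gamma(Uy),\qquad\chi=\Gamma^*(\nu+U\chi\,\ud r).
\]
They depend continuously on the data and holomorphically on $U$. By Fubini's theorem,
\begin{equation}\label{dual}
\int f\,(\ud\nu+U\chi\,\ud r)=\int y[U,f]\,\ud\nu .
\end{equation}

Call a real continuous $f$ \emph{$t$-admissible} if
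\begin{equation}\label{kato}
|y[U,f]|\le y[\Re U,f]\quad\text{on }[t,T]
\end{equation}
for every $U\in L^2$ vanishing on $[0,t]$. These functions form a closed convex cone, and they are nonnegative on $[t,T]$.

\begin{lemma}\label{L:adm}
Let $x\ge0$ and $t\in[0,T]$.
\begin{enumerate}
\item[(i)] Let $u\in L^2$ be nonnegative on $[t,T]$. If $f=x+\Gamma u$ is nonnegative on $[0,t]$, then $f$ is $t$-admissible.
\item[(ii)] Let $Z$ be a real continuous semimartingale such that $\|\int h\,\ud Z\|_{L^p}\le C_p\|h\|_2$ for all $p$ and all deterministic $h$. Put $g_t(s)=x+\int_0^t\Gamma(s,r)\,\ud Z_r$ and $\epsilon_t=\max_{s\le t}g_t(s)^-$. Then $g_t+\epsilon_t$ is almost surely $t$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The maps $s\mapsto\Gamma_{i,M}(s,\cdot)\in L^2$ are equicontinuous, so they converge uniformly. After increasing $x$ by an arbitrarily small amount, we may thus assume that $\Gamma\in\mathcal K$ and $f>0$ on $[0,t]$. For $\Gamma\in\mathcal K$, the implication defining preservation of nonnegativity remains true when the same constant $c\ge0$ is added to all the sums \citep[Proposition 7.1]{AAS25}.

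Take a partition $(t_j)$ containing $t$. Let $u_j$ and $U_j$ be the integrals of $u$ and $U$ over $(t_{j-1},t_j]$, and let $\gamma_j=\Gamma(t_j,t_j)$. Define $c_j$ recursively by
\[
y_{j-}=x+\sum_{l<j}\Gamma(t_j,t_l)c_l,\qquad y_j:=y_{j-}+\gamma_jc_j=e^{\gamma_jU_j}(y_{j-}+\gamma_ju_j).
\]
Then $c_j=u_j+U_jy_{j-}+O\bigl((|u_j|+|U_j|)^2(1+|y_{j-}|)\bigr)$. By the discrete Gr\"onwall lemma, the scheme converges uniformly to $y[U,f]$ as the mesh vanishes.

Let $\bar y_j,\bar c_j$ be the scheme for $\Re U$. For a fine mesh, $y_j=\bar y_j>0$ when $t_j\le t$. Suppose that $t_j>t$ and $|y_l|\le\bar y_l$ for all $l<j$. Apply the preservation property to the numbers $\bar c_l-\Re(e^{\ii\theta}c_l)$, $l<j$, and the constant $x(1-\cos\theta)$. As $\theta$ is arbitrary, $|y_{j-}|\le\bar y_{j-}$. Since $u_j\ge0$, we get $|y_j|\le\bar y_j$. Induction and a passage to the limit give \eqref{kato}.

(ii) Let $u^j$ be the slope of the linear interpolation of $Z$ on the dyadic partition of $[0,t]$ of order $j$, and let $u^j=0$ after $t$. Then $\Gamma u^j(s)=\int_0^t(P_j\Gamma(s,\cdot))\,\ud Z$, where $P_j$ is the orthogonal projection on step functions. Since $P_j$ is a contraction, Kolmogorov's criterion holds uniformly in $j$. Thus $x+\Gamma u^j\to g_t$ uniformly in probability, and almost surely along a subsequence. Apply (i) with the constant $x+\epsilon_t+\|x+\Gamma u^j-g_t\|_\infty$, and use that the cone is closed.
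\end{proof}

\begin{lemma}\label{L:comp}
Let $f$ be $t$-admissible, let $U,U_1,U_2\in L^2$ vanish on $[0,t]$ with $U_1,U_2$ real, and let $\vartheta\in(0,1)$. On $[t,T]$:
\begin{enumerate}
\item[(i)] if $U_1\le U_2$, then $0\le y[U_1,f]\le y[U_2,f]$;
\item[(ii)] if $\Re U=(1-\vartheta)U_1+\vartheta U_2$, then $|y[U,f]|\le y[U_1,f]^{1-\vartheta}y[U_2,f]^\vartheta$;
\item[(iii)] $y[U_1,1]\ge\exp(\Gamma U_1)$.
\end{enumerate}
For $\nu\ge0$ and arbitrary potentials in $L^2$, the inequalities \eqref{kato}, (i) and (ii) hold almost everywhere with $\chi[\cdot,\nu]$ in place of $y[\cdot,f]$.
\end{lemma}

\begin{proof}
The difference in (i) is $y[U_2,\Gamma u]$ with $u=(U_2-U_1)y[U_1,f]\ge0$, so Lemma~\ref{L:adm} applies. For (ii), consider the entire function $z\mapsto y[(1-z)U_1+zU_2+\ii\Im U,f](s)$. It is bounded on the strip $0\le\Re z\le1$ by \eqref{kato}, and we apply the three lines theorem. By (ii), $y[\vartheta U_1,1]\le y[U_1,1]^\vartheta$, and (iii) follows by differentiating at $\vartheta=0$. Finally, \eqref{dual} gives $\int u\,\chi[U,\nu]=\int y[U,\Gamma u]\,\ud\nu$, and $\Gamma u$ is $0$-admissible for $u\ge0$. H\"older's inequality and Lebesgue differentiation yield the last statement.
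\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{S:prop}

We work in the setting of Section~\ref{S:near}. The constants $c,C$ do not depend on $\delta$, $\vartheta$, $k$, $\psi$, or on the solution. We write $y_i$ and $\chi_i$ for the solution maps associated with $\Gamma_i$.

\subsection{Estimates for the Riccati--Volterra equation}
For $\psi\in L^2([0,T];\R^n)$, consider the system
\begin{equation}\label{ric}
\Psi=\ii\psi+\sum_{i=1}^m\varphi_ie_i,\qquad q_i=\tfrac12\Psi^\top\bar A^i\Psi\quad(0\le i\le m),\qquad\varphi_i=\Gamma_i^*q_i\quad(1\le i\le m).
\end{equation}
Put $\lambda_i=-\Re\varphi_i$ and $\kappa_i=\bar A^i_{ii}\ge c$ for $i\ge1$, and $\lambda_0=\kappa_0=0$. Put also
\[
Q_i=(\Im\Psi)^\top\bar A^i\Im\Psi,\qquad R_i=\lambda_i+\sqrt{Q_i},\qquad R=\sum_{i=0}^mR_i,\qquad\Lambda=2+\|\psi\|_2 .
\]
Since $\bar A^ie_j=0$ for $1\le j\le m$ with $j\ne i$, the equations for the $\varphi_i$ are decoupled, and
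\begin{equation}\label{req}
\Re q_i=\tfrac12(\kappa_i\lambda_i^2-Q_i).
\end{equation}

\begin{lemma}\label{L:ric}
The system \eqref{ric} has a unique solution in $L^2$, and $\Psi$ on $[t,T]$ depends only on $\psi$ on $[t,T]$. Moreover:
\begin{enumerate}
\item[(a)] $\lambda_i\ge0$, $\|\Psi\|_2\le C\Lambda^2$, $|\Pi_i\Psi|\le CR_i$ and $|\Psi|\le CR$;
\item[(b)] for all $t$, $\ \int_t^TR\le C\log\Lambda+C\int_t^T\bigl(Q_0+\sum_{i=1}^m\lambda_i\bigr)$;
\item[(c)] for all sufficiently small $\varepsilon>0$, uniformly in $\psi$, all $i\ge1$ and all $r$,
\[
\bigl\|\chi_i[-\tfrac34\kappa_i\lambda_i+\varepsilon R_i,\dir_r]\bigr\|_2\le C\Lambda^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We fix $i\ge1$ and drop it from the notation where possible.

(a) A contraction argument gives a unique local solution, backward from $T$, which extends as long as its $L^2$ norm stays bounded. By \eqref{req},
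\begin{equation}\label{lam}
\lambda=\chi[-\tfrac12\kappa\lambda,\tfrac12Q\,\ud r]\ge0 .
\end{equation}
Next, $\varphi=-\chi[U,\frac12\psi^\top\bar A\psi\,\ud r]$ with $U=\frac12\kappa\varphi+\ii(\bar A\psi)_i$. As $\Re U\le0$, Lemma~\ref{L:comp} gives $|\varphi|\le\Gamma^*(\frac12\psi^\top\bar A\psi)$. So the solution is global and $\|\Psi\|_2\le C\Lambda^2$. The bound on $\Pi_i\Psi$ follows from $\bar A^i\ge c_0\Pi_i$, and the bound on $\Psi$ from the fact that the $E_i$ span $\R^n$.

(b) Since $\sqrt{Q_0}\le1+Q_0$, it suffices to bound $\int_t^T\sqrt{Q_i}$ for $i\ge1$. Extend $\lambda$ and $Q$ by zero to $[0,T+1]$ and put $\epsilon=(1+\int Q)^{-1}$. On $[0,T+1]$, let $y$ solve
\[
y=\epsilon+\Gamma u,\qquad u=\ind_{[t,T+1]}\,(1-\tfrac12\kappa\lambda y).
\]
By Lemma~\ref{L:comp}(i) and (iii), $y$ is positive and $y\le C$. Integrate this equation against $\frac12(Q-\kappa\lambda^2)\ind_{[t,T]}$ and use \eqref{lam}. The terms in $\kappa\lambda^2y$ cancel, and we get
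\[
\int_t^TyQ\le1+2\int_t^T\lambda .
\]
On the other hand, $y=y[u/y,\epsilon]$. Lemma~\ref{L:comp}(iii) therefore gives $\Gamma(u/y)\le\log(y/\epsilon)\le C\log\Lambda$. Integrating over $[0,T+1]$ and using Assumption~\ref{A:pos}(ii), we find
\[
\int_t^T\frac1y\le C\log\Lambda+C\int_t^T\lambda .
\]
We conclude with $2\sqrt Q\le yQ+1/y$.

(c) For a small constant $c_1>0$, the equation $h=\Gamma^*(c_1\dir_r+h^2\,\ud s)$ has a solution $h\ge0$ with $\|h\|_2\le C$, by contraction in a small ball of $L^2$. Let $U=-\frac34\kappa\lambda+\varepsilon(\lambda+\sqrt Q)$. By \eqref{lam}, $\lambda+h=\chi[U,c_1\dir_r+v\,\ud s]$, where
\[
v=\tfrac12Q+h^2+\tfrac14\kappa\lambda^2+\tfrac34\kappa\lambda h-\varepsilon(\lambda+\sqrt Q)(\lambda+h).
\]
For small $\varepsilon$ we have $v\ge0$, hence $0\le c_1\chi[U,\dir_r]\le\lambda+h$.
\end{proof}

\subsection{A signed product and two positive products}
Take $\delta$ small enough for Lemma~\ref{L:cont} to apply, and fix a solution $(X,Z)$. By that lemma, $X$ stays in $\C$ and has bounded moments. For $1\le i\le m$, set
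\[
g^i_t(s)=X_0^i+\int_0^t\Gamma_i(s,r)\,\ud Z^i_r .
\]
We also set $X^0=X^*=g^0=1$. By Lemma~\ref{L:adm}(ii), $g^i_t$ is $t$-admissible. The drift is bounded and $|a|\le C(1+|x|)$, so the Burkholder--Davis--Gundy inequality bounds the $L^p$ norms of $X_s$ and $g_t^i(s)$ by $C+C\sqrt p\,(1+\sup_r\|X_r\|_{L^p})^{1/2}$. It follows that
\begin{equation}\label{mom}
\sup_{t,s}\|g^i_t(s)\|_{L^p}\le Cp,\qquad p\ge1 .
\end{equation}

Given $\psi$, define
\[
S_t=\ii\int_0^t\psi\cdot\ud Z+\int_t^T\Bigl(\bar b\cdot\Psi+\sum_{i=0}^mg^i_t\,q_i\Bigr)\ud s,\qquad D_t=-\Re S_t .
\]
The stochastic Fubini theorem and \eqref{ric} give
\begin{equation}\label{dS}
\ud S_t=\Psi(t)\cdot(\ud Z_t-\bar b\,\ud t)-\sum_{i=0}^mX^i_t\,q_i(t)\,\ud t .
\end{equation}
By \eqref{dual}, \eqref{req} and \eqref{lam}, for $i\ge1$ we have
\[
-\int_t^Tg^i_t\Re q_i=\frac12\int_t^Ty_i[-\tfrac12\kappa_i\lambda_i\ind_{[t,T]},g^i_t]\,Q_i\ge0 .
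\]
Therefore
\begin{equation}\label{Dlow}
D_t\ge c\int_t^T\Bigl(Q_0+\sum_{i=1}^m\lambda_i\Bigr).
\end{equation}

A \emph{spine} is a pair $(i,r)$ with $1\le i\le m$ and $r\in(0,T]$, and we call $i$ its type. Given a spine, a potential $U\in L^2$ and $\varrho>0$, let $\chi=\chi_i[U,\dir_r]$. For $t\le r$, define
\begin{equation}\label{ell}
\ell_t=g^i_t(r)+\int_t^r(g^i_tU+\varrho\bar b_i)\chi\,\ud s=y_i\bigl[U\ind_{[t,T]},\,g^i_t+\varrho\Gamma_i(\bar b_i\ind_{[t,T]})\bigr](r),
\end{equation}
where the second equality is \eqref{dual}. Then $\ell_r=X^i_r$, and the stochastic Fubini theorem gives
\begin{equation}\label{dell}
\ud\ell_t=\chi(t)\bigl(\ud Z^i_t-\varrho\bar b_i\,\ud t-U(t)X^i_t\,\ud t\bigr).
\end{equation}

Fix $\varepsilon>0$ small enough for Lemma~\ref{L:ric}(c) to hold and for
\begin{equation}\label{eps}
-\tfrac34D_t+\varepsilon\int_t^TR\le C\log\Lambda .
\end{equation}
This is possible by Lemma~\ref{L:ric}(b) and \eqref{Dlow}. Put $\zeta=\vartheta/(1-\vartheta)$ and $\omega=1+\zeta/4$. For each spine we use three choices of $(U,\varrho)$:
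\[
\bigl((\bar A^i\Psi)_i,\,1\bigr),\qquad\bigl(-\omega\kappa_i\lambda_i-\zeta\varepsilon R_i,\,\tfrac12\bigr),\qquad\bigl(-\tfrac34\kappa_i\lambda_i+\varepsilon R_i,\,\tfrac12\bigr).
\]
They define $(\chi,\ell)$, $(\hat\chi,\hat\ell)$ and $(\check\chi,\check\ell)$ respectively. The last four of these quantities are nonnegative.

A \emph{state} is a triple $\st=(r,\psi,\mathcal L)$, where $\mathcal L$ is a finite list of spines whose times are at least $r$. For $t\le r$, set
\[
\Phi^\st_t=e^{S_t}\prod_{l\in\mathcal L}\ell^l_t,\qquad
\hat\Phi^\st_t=e^{-\omega D_t-\zeta\varepsilon\int_t^TR}\prod_{l\in\mathcal L}\hat\ell^l_t,\qquad
\check\Phi^\st_t=e^{-\frac34D_t+\varepsilon\int_t^TR}\prod_{l\in\mathcal L}\check\ell^l_t .
\]
We have $\Re(\bar A^i\Psi)_i=-\kappa_i\lambda_i$, $(1-\vartheta)\omega+\frac34\vartheta=1$ and $(1-\vartheta)\zeta=\vartheta$. Hence Lemma~\ref{L:comp} and \eqref{ell} yield
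\begin{equation}\label{interp}
|\chi_l|\le\hat\chi_l^{1-\vartheta}\check\chi_l^\vartheta\le\check\chi_l,\qquad
|\Phi^\st_t|\le2^{|\mathcal L|}(\hat\Phi^\st_t)^{1-\vartheta}(\check\Phi^\st_t)^\vartheta\le2^{|\mathcal L|}\check\Phi^\st_t .
\end{equation}
The factor $2$ per spine accounts for the change from $\varrho=1$ to $\varrho=\frac12$.

\subsection{One step of the expansion}
A \emph{move} $\mv$ from $\st$ has an index $i$ and removes a set $J\subset\mathcal L$. There are three kinds:
\begin{itemize}
\item a \emph{drift move} has $i=*$ and $|J|\le1$;
\item a \emph{diffusion move} has $0\le i\le m$ and $|J|\le2$, with all spines in $J$ of type $i$;
\item a \emph{merger} has $1\le i\le m$ and $|J|=2$, with both spines of type $i$.
\end{itemize}
Let $\pi_\mv=\dir_0$ for mergers and $\pi_\mv=\pi$ otherwise. When performed at time $t<r$ with frequency $\eta$, the move produces the state
\[
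\st'=\bigl(t,\ \psi+\Gamma(t,\cdot)^\top\eta,\ \mathcal L'\bigr).
\]
Here $\mathcal L'$ is $\mathcal L\setminus J$, with the spine $(i,t)$ added if $1\le i\le m$. The function $\psi$ is unchanged after time $t$, and so are $\Psi$ and the old spines. Writing $\st\setminus J$ for the state with $J$ removed, we thus have
\begin{equation}\label{child}
\Phi^{\st'}_t=e^{\ii\eta\cdot(X_t-X_0)}X^i_t\,\Phi^{\st\setminus J}_t,\qquad\hat\Phi^{\st'}_t=X^i_t\,\hat\Phi^{\st\setminus J}_t .
\end{equation}
We attach to the move the weight
\[
\hat w=R(t)^{1-|J|}\prod_{l\in J}\hat\chi_l(t)\quad\text{if }i=*,\qquad\hat w=R_i(t)^{2-|J|}\prod_{l\in J}\hat\chi_l(t)\quad\text{otherwise},
\]
and we define $\check w$ in the same way with $\check\chi$. All these objects depend continuously in $L^2$ on the parameters of the state, and we use jointly measurable versions.

\begin{lemma}\label{L:step}
There are deterministic weights $w$, independent of the solution, such that
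\begin{equation}\label{step1}
\E\Phi^\st_r=\Phi^\st_0+\sum_\mv\int_0^r\!\!\int w\;\E\Phi^{\st'}_t\,\pi_\mv(\ud\eta)\,\ud t .
\end{equation}
They satisfy $|w|\le C\hat w^{1-\vartheta}\check w^\vartheta$ for mergers, and $|w|\le C\delta\,\hat w^{1-\vartheta}\check w^\vartheta$ for the other moves. Moreover, there are $c_\vartheta,\delta_\vartheta>0$ such that, for $\delta\le\delta_\vartheta$,
\begin{equation}\label{step2}
\E\hat\Phi^\st_r\ge c_\vartheta\sum_\mv\int_0^r\!\!\int\hat w\;\E\hat\Phi^{\st'}_t\,\pi_\mv(\ud\eta)\,\ud t .
\end{equation}
\end{lemma}

\begin{proof}
We apply It\^o's formula using \eqref{dS} and \eqref{dell}. The exponential factors in $\Phi$ and $\hat\Phi$ are bounded by $1$ by \eqref{Dlow}, and the other factors have bounded moments. So the local martingales that appear are martingales. Let $\tilde b=b(t,X_t)-\bar b$, $\tilde A^i=A^i(t,X_t)-\bar A^i$ and $\tilde\kappa_i=\tilde A^i_{ii}$, with $\tilde\kappa_0=0$. All of these are bounded by $C\delta$. For $1\le i,j\le m$, note that $\ud\langle Z^i,Z^j\rangle=\ind_{i=j}X^i(\kappa_i+\tilde\kappa_i)\,\ud t$.

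The choices of $q_i$ and of the potential $(\bar A^i\Psi)_i$ cancel the terms with frozen coefficients, except those involving two spines. The drift of $\Phi^\st$ is
\begin{align*}
&\Bigl(\tilde b\cdot\Psi+\frac12\sum_{i=0}^mX^i\,\Psi^\top\tilde A^i\Psi\Bigr)\Phi^\st
+\sum_{l}\bigl(\tilde b_i+X^i(\tilde A^i\Psi)_i\bigr)\chi_l\,\Phi^{\st\setminus l}\\
&\qquad+\sum_{\{l,l'\}}X^i(\kappa_i+\tilde\kappa_i)\,\chi_l\chi_{l'}\,\Phi^{\st\setminus\{l,l'\}} .
\end{align*}
In the last two sums $i$ is the type of $l$, and the last sum runs over pairs of the same type. The terms with $\kappa_i$ are the mergers. In the other terms we insert \eqref{pert} and use \eqref{child}. This gives \eqref{step1}. The bounds on $w$ follow from Lemma~\ref{L:ric}(a) and \eqref{interp}.

In the same way, by \eqref{req}, the drift of $\hat\Phi^\st$ is
\begin{align*}
&\Bigl(\zeta\varepsilon R-\omega\sum_{i=1}^m\lambda_i\tilde b_i+\frac\omega2\sum_{i=0}^mX^i\bigl(Q_i+(\tfrac\zeta4\kappa_i+\omega\tilde\kappa_i)\lambda_i^2\bigr)\Bigr)\hat\Phi^\st\\
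&\qquad+\sum_l\Bigl(\tfrac12\bar b_i+\tilde b_i+X^i(\zeta\varepsilon R_i-\omega\tilde\kappa_i\lambda_i)\Bigr)\hat\chi_l\,\hat\Phi^{\st\setminus l}\\
&\qquad+\sum_{\{l,l'\}}X^i(\kappa_i+\tilde\kappa_i)\,\hat\chi_l\hat\chi_{l'}\,\hat\Phi^{\st\setminus\{l,l'\}} .
\end{align*}
If $\delta$ is small compared with $\zeta$, the three coefficients are at least
\[
c_\vartheta\Bigl(R+\sum_{i=0}^mX^iR_i^2\Bigr),\qquad c_\vartheta(1+X^iR_i),\qquad 2c_\vartheta X^i
\]
respectively. Since $\hat\Phi^\st_0\ge0$, \eqref{step2} follows from \eqref{child}.
\end{proof}

\subsection{Summing over histories}
Start from $\st_0=(T,\psi,\emptyset)$, for which $\Phi_T=e^{\ii\int\psi\cdot\ud Z}$ and $\hat\Phi_T=1$. A \emph{history} of length $k$ is a sequence of moves $\mv_j$, times $T>t_1>\dots>t_k>0$ and frequencies $\eta_j$. It leads to a state $\st_k$. We write $\ud\mathsf h$ for the sum over moves combined with integration against $\prod_j\pi_{\mv_j}(\ud\eta_j)\,\ud t_j$. Iterating \eqref{step2} gives
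\begin{equation}\label{budget}
\int\Bigl(\prod_{j\le k}\hat w_j\Bigr)\E\hat\Phi^{\st_k}_{t_k}\,\ud\mathsf h\le c_\vartheta^{-k}.
\end{equation}

For the second positive product a crude bound is enough. Put $\Lambda_*=2+\|\psi\|_2+\sum_j|\eta_j|$. Every state along the history has $\Lambda\le C\Lambda_*$ and at most $k$ spines. By Lemma~\ref{L:ric}, $\|R\|_2$ and $\|\check\chi_l\|_2$ are at most $C\Lambda_*^2$. Consequently
\[
\int\check w_j\,\ud t_j\le C\Lambda_*^4,
\]
uniformly in $t_1,\dots,t_{j-1}$. By \eqref{mom} and \eqref{ell}, $\|\check\ell^l_t\|_{L^k}\le Ck\Lambda_*^4$. Together with \eqref{eps}, this gives $\E\check\Phi^{\st_k}_t\le(Ck)^k\Lambda_*^{Ck}$ for all $t\le t_k$.

Label the spines by the step at which they are created. There are then at most $(Ck^2)^k$ sequences of moves. Fix one of them and fix the frequencies, and integrate in $t_k,t_{k-1},\dots,t_1$, in this order. By \eqref{tails}, the $L^{Ck}$ norm of $\Lambda_*$ is at most $2+\|\psi\|_2+Ck^{1+\varsigma}/\delta$. We obtain
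\begin{equation}\label{crude}
\int\Bigl(\prod_{j\le k}\check w_j\Bigr)\E\check\Phi^{\st_k}_{t_k}\,\ud\mathsf h\le C^k\bigl(k/\delta+\|\psi\|_2\bigr)^{K_0k},
\end{equation}
where $K_0$ does not depend on $\vartheta$.

Now iterate \eqref{step1} $k$ times. All the integrals converge absolutely, by \eqref{interp} and the estimates just made. The terms containing $\Phi^{\st_j}_0$, $j<k$, are deterministic and do not depend on the solution. The remainder is
\[
\mathcal R_k=\int\Bigl(\prod_{j\le k}w_j\Bigr)\E\Phi^{\st_k}_{t_k}\,\ud\mathsf h .
\]
A merger lowers the number of spines by one, and any other move raises it by at most one. As there is no spine initially, at least $k/2$ of the moves are not mergers and carry a factor $\delta$. We apply \eqref{interp} and H\"older's inequality, followed by \eqref{budget} and \eqref{crude}, to get
\[
|\mathcal R_k|\le(C\delta^{1/2})^k\,c_\vartheta^{-(1-\vartheta)k}\bigl(k/\delta+\|\psi\|_2\bigr)^{K_0\vartheta k}.
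\]
This holds for both solutions, which proves Proposition~\ref{prop:main}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{S:thm}

For existence, extend $b$ and $a$ to $\R^d$ by composing with the projection on $\C$, and apply Lemma~\ref{L:cont} with $\tau=0$. We turn to uniqueness.

\subsection{Reduction to uniform coefficients}
Fix $L>|X_0|$, and let $\tau_L$ be the minimum of $T$ and the first time at which $|X|=L$. On the compact set $\C_L=\C\cap\{|x|\le L\}$, Assumption~\ref{A:coef}(ii) provides $C_L$ such that $b_i(x)+C_Lx_i>0$ for $1\le i\le m$. Put
\[
h=C_L\sum_{i=1}^m\frac{e_i}{A^i_{ii}},\qquad\text{so that}\qquad(ah)_i=C_Lx_i,\quad1\le i\le m .
\]
Let $0\le\phi_L\le1$ be a Gevrey cutoff equal to $1$ on $\C_L$ and supported in a small neighbourhood of it. Define on $\R^d$
\[
b^\circ=\phi_L(b+ah)+(1-\phi_L)(1,\dots,1)^\top,\qquad A^{i\circ}=\phi_LA^i+(1-\phi_L)\Pi_i .
\]
These coefficients satisfy global Gevrey bounds with some exponent $\varsigma>1$. For some $c_0>0$, they satisfy $b_i^\circ\ge c_0$ for $1\le i\le m$ and $c_0\Pi_i\le A^{i\circ}\le c_0^{-1}\Pi_i$.

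Let $(X,Z)$ be a $\C$-valued solution, and let $M$ be the local martingale part of $Z$. Change the measure by the stochastic exponential of $\int_0^{\cdot\wedge\tau_L}h(X)\cdot\ud M$, whose bracket is bounded. Under the new measure, $(X,Z)$ solves the equation with coefficients $(b^\circ,A^{i\circ})$ up to $\tau_L$. By Lemma~\ref{L:cont} it can be continued to a solution of that equation on $[0,T]$.

Suppose that this last equation is unique in law. Then the law of the stopped pair under the new measure is determined. The density is a measurable functional of the stopped pair, so its law under the original measure is determined too. Letting $L\to\infty$ gives the theorem. It thus suffices to treat $(b^\circ,A^{i\circ})$, which we rename $(b,A^i)$.

\subsection{The equation in a tube}
For a large integer $N$, set
\[
t_j=jT/N,\qquad\delta=N^{-\gamma/2},\qquad\mathcal Y=\delta\mathbb Z^d\cap[-N,N]^d .
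\]
Choose compactly supported Gevrey functions $\phi,\rho:\R^d\to[0,1]$ of exponent $\varsigma$. We require that $\phi=1$ on $[-2,2]^d$, that $\rho$ is supported in $[-1,1]^d$, and that $\sum_{z\in\mathbb Z^d}\rho(\cdot-z)=1$. Put $\rho_y(x)=\rho((x-y)/\delta)$.

For $\by=(y_0,\dots,y_{N-1})\in\mathcal Y^N$ and $t\in[t_j,t_{j+1})$, define
\[
b^\by(t,x)=b(y_j)+\phi\Bigl(\frac{x-y_j}\delta\Bigr)\bigl(b(x)-b(y_j)\bigr),
\]
and define $A^{i,\by}$ in the same way. We call the resulting SVE the $\by$-equation. Its coefficients equal the original ones when $|x-y_j|_\infty\le2\delta$.

The functions $v\mapsto\delta^{-1}\phi(v)(b(y+\delta v)-b(y))$ have a fixed support and Gevrey bounds that are uniform in $y$ and $\delta$. Repeated integration by parts bounds their Fourier transforms by $C\exp(-c|\xi|^{1/\varsigma})$. The same holds for $A^i$ and for $\rho$. Let $\pi$ have density proportional to $\exp(-c|\delta\eta|^{1/\varsigma})$. After decreasing $c_0$, every $\by$-equation is of the form \eqref{pert}--\eqref{tails}, with constants independent of $N$ and $\by$. Moreover, each $\rho_y(x)$ is the integral against $\pi$ of $e^{\ii\eta\cdot x}$ times a function bounded by $C$.

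\begin{lemma}\label{L:tube}
Let $F(Z)$ be a trigonometric polynomial in finitely many values of $Z$. For $N$ large enough, all $\by\in\mathcal Y^N$ and all $j<N$, the expectations of
\[
F(Z)\prod_{l\le j}\rho_{y_l}(X_{t_l})
\]
under two solutions of the $\by$-equation differ by at most $e^{-N^2}$.
\end{lemma}

\begin{proof}
The functional is a mixture of exponentials $e^{\ii\int\psi\cdot\ud Z}$ with total weight at most $C_FC^N$. In this mixture $\|\psi\|_2\le C_F+C\sum_{l\le j}|\eta_l|$, where the $\eta_l$ are independent with law $\pi$. Apply Proposition~\ref{prop:main} with $k=N^2$. By \eqref{tails}, the $L^{K_0k}$ norm of $k/\delta+\|\psi\|_2$ is at most a fixed power of $N$. The difference is therefore at most
\[
C_FC^N\bigl(C_\vartheta N^{-\gamma/4+K_1\vartheta}\bigr)^{N^2},
\]
where $K_1\ge1$ does not depend on $\vartheta$. Take $\vartheta=\gamma/(8K_1)$, and then $N$ large.
\end{proof}

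\subsection{Conclusion}
For every $N$ and $\by$, fix one solution $(X^\by,Z^\by)$ of the $\by$-equation, and set
\[
p_N(F)=\sum_{\by\in\mathcal Y^N}\E\Bigl[F(Z^\by)\prod_{j<N}\rho_{y_j}(X^\by_{t_j})\Bigr].
\]
The number of terms is $e^{O(N\log N)}$. Hence $\epsilon_N:=|\mathcal Y|^Ne^{-N^2}$ satisfies $N\epsilon_N\to0$.

\emph{The total mass is asymptotically at most one.} Let $\by^j=(y_0,\dots,y_j,0,\dots,0)$ and
\[
m_j=\sum_{y_0,\dots,y_j}\E\prod_{l\le j}\rho_{y_l}\bigl(X^{\by^j}_{t_l}\bigr).
\]
The $\by^{j-1}$-equation and the $\by^j$-equation coincide before $t_j$. By Lemmas~\ref{L:cont} and~\ref{L:tube}, replacing $X^{\by^j}$ by $X^{\by^{j-1}}$ changes each term by at most $e^{-N^2}$. After this replacement we can sum over $y_j$, using $\sum_y\rho_y\le1$. This gives $m_j\le m_{j-1}+\epsilon_N$. Since $m_0\le1$,
\begin{equation}\label{mass}
p_N(1)=m_{N-1}\le1+o(1).
\end{equation}

\emph{Every solution is dominated.} Let $(X,Z)$ be any solution of the original equation, and let $F$ be a trigonometric polynomial with $0\le F\le1$. Let $\Omega_N$ be the event that $|X|_\infty\le N-1$ on $[0,T]$ and $|X_t-X_{t_j}|_\infty\le\delta$ on each $[t_j,t_{j+1}]$. Since $X$ is H\"older continuous of some order larger than $\gamma/2$, we have $\mathbb P(\Omega_N)\to1$.

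The pair $(X,Z)$ solves the $\by$-equation up to the stopping time
\[
\tau_\by=T\wedge\inf\bigl\{t:\ t\in[t_j,t_{j+1})\text{ and }|X_t-y_j|_\infty>2\delta\text{ for some }j\bigr\}.
\]
On $\Omega_N\cap\{\prod_j\rho_{y_j}(X_{t_j})>0\}$, we have $\tau_\by=T$. Continue $(X,Z)$ after $\tau_\by$ to a solution of the $\by$-equation. As the integrand is nonnegative, Lemma~\ref{L:tube} yields
\[
\E\Bigl[F(Z)\prod_{j<N}\rho_{y_j}(X_{t_j})\,;\,\Omega_N\Bigr]\le\E\Bigl[F(Z^\by)\prod_{j<N}\rho_{y_j}(X^\by_{t_j})\Bigr]+e^{-N^2}.
\]
On $\Omega_N$, the products on the left sum to $1$ over $\by$. Hence $\E F(Z)\le p_N(F)+o(1)$.

The same bound for $1-F$, combined with \eqref{mass}, gives $p_N(F)\le\E F(Z)+o(1)$. Thus
\[
\E F(Z)=\lim_{N\to\infty}p_N(F),
\]
and the right-hand side does not depend on the solution. This determines the law of $Z$. Each $X_t-X_0$ is a limit in probability of fixed linear combinations of increments of $Z$, so the law of $(X,Z)$ is determined as well. \qed

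\appendix
\section{Continuation of solutions}

\begin{lemma}\label{L:cont}
Let Assumptions~\ref{A:reg} and~\ref{A:pos} hold, and let $X_0\in\C$. Let $b(t,x)$ and $a(t,x)\ge0$ be defined on $[0,T]\times\R^d$, piecewise constant in $t$ and continuous in $x$, with $|b|+|a|^{1/2}\le C(1+|x|)$. Assume that $b_i\ge0$ and $a_{ii}=0$ whenever $1\le i\le m$ and $x_i\le0$.
\begin{enumerate}
\item[(i)] For every solution, $X$ has bounded moments of all orders, is H\"older continuous of any order less than $\gamma$, and stays in $\C$. Moreover,
\begin{equation}\label{Lp}
\Bigl\|\int_0^Th\cdot\ud Z\Bigr\|_{L^p}\le C_p\|h\|_2\quad\text{for all deterministic }h .
\end{equation}
\item[(ii)] If a continuous pair $(X,Z)$ solves the equation up to a stopping time $\tau\le T$, then $(X,Z,\tau)$ can be coupled with a solution on $[0,T]$ that coincides with $(X,Z)$ on $[0,\tau]$.
\end{enumerate}
\end{lemma}

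\begin{proof}
(i) Let $\tau_L$ be the first time at which $|X|=L$, and let $p\ge2$. The bounded function $f(t)=\|X_t\ind_{t<\tau_L}\|_{L^p}^2$ satisfies
\[
f(t)\le C+C\int_0^t|\Gamma(t,s)|^2f(s)\,\ud s .
\]
By \eqref{holder}, iteration over short intervals bounds $f$ uniformly in $L$. This gives the moment bounds and \eqref{Lp}. H\"older continuity follows from Kolmogorov's criterion.

Suppose that $X^i$ takes a negative value for some $i\le m$, and consider the first time at which it attains its minimum. Just before that time there are rationals $t<s$ such that $X^i\le0$ on $[t,s]$ and $X^i_s<-\epsilon_t$, where $\epsilon_t=\max_{[0,t]}(X^i)^-$. On $[t,s]$ the process $Z^i$ has no martingale part and a nonnegative drift. Hence $X^i_s\ge g^i_t(s)$, with $g_t^i$ as in Lemma~\ref{L:adm}(ii). That lemma gives $g^i_t(s)\ge-\epsilon_t$ almost surely for all rational $t<s$, a contradiction.

(ii) Take an independent Brownian motion $B'$. Let $Z^j=Z$ on $[0,\tau]$, and after $\tau$ use the Euler scheme
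\[
\ud Z^j_t=b\bigl(t,X^j_{\lfloor jt\rfloor/j}\bigr)\,\ud t+a^{1/2}\bigl(t,X^j_{\lfloor jt\rfloor/j}\bigr)\,\ud B'_t,\qquad X^j_t=X_0+\int_0^t\Gamma(t,s)\,\ud Z^j_s .
\]
The moment bounds in (i) and \eqref{Lp} hold uniformly in $j$, so $(X^j,Z^j,X,Z,\tau)$ is tight. The drift and covariance of $Z^j$ differ from $b(t,X^j_t)$ and $a(t,X^j_t)$ by terms that vanish in $L^2(\ud t\otimes\mathbb P)$. For any limit point $(\tilde X,\tilde Z)$, the process $\tilde Z$ therefore has the required drift and covariance in the filtration generated by $(\tilde X,\tilde Z)$. The identity $\tilde X_t=X_0+\int_0^t\Gamma(t,s)\,\ud\tilde Z_s$ follows by approximating $\Gamma(t,\cdot)$ with step functions and using \eqref{Lp}. Finally, equality of two continuous paths on $[0,\tau]$ is a closed condition on the paths and $\tau$, so it holds in the limit.
\end{proof}

\end{document}
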